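\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,textwidth=14cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bu}{\mathbf{u}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Fourier's and Darcy's laws for the Boltzmann equation in a periodic array of elastic scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

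\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear hard-sphere Boltzmann equation in a periodic array of convex scatterers with purely specular reflection. The period, the size of the scatterers and the mean free path are all of order $\eps$. On the diffusive time scale we prove convergence, with a pointwise error of order $\eps$, to a local Maxwellian. Its density and temperature solve a quasilinear parabolic system that couples Darcy's law with Fourier's law, and the transport matrix is symmetric and positive definite. The convergence holds as long as the limit stays smooth and positive. Neither small data nor a finite horizon is required. The proof rests on a kinetic Korn inequality, uniform in the number of scatterers, which shows that elastic walls damp the momentum of the gas.
\end{abstract}

\section{Introduction}

This paper derives the laws of mass and heat transport for a gas that fills the space between fixed, perfectly elastic scatterers. Let $\Omega^\eps$ be the three-dimensional torus with an $\eps$-periodic family of convex bodies removed. The distribution function $F^\eps(t,x,v)$ of the gas solves
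\begin{equation}\label{micro}
\left\{
\begin{aligned}
\eps^2\partial_tF^\eps+\eps\, v\cdot\nabla_xF^\eps&=Q(F^\eps,F^\eps)&&\text{for }x\in\Omega^\eps,\\
F^\eps(t,x,v)&=F^\eps\bigl(t,x,v-2(v\cdot\hat n)\hat n\bigr)&&\text{for }x\in\partial\Omega^\eps,
\end{aligned}\right.
\end{equation}
where $Q$ is the hard-sphere collision operator and $\hat n$ is the unit normal.

Physically, \eqref{micro} is a periodic Lorentz gas whose particles also collide with each other. The walls exchange neither energy nor tangential momentum with the gas, so they impose no temperature and exert no shear stress. Still, one expects the array to destroy momentum, so that mass and energy spread by two coupled diffusion equations. Deriving such equations when the scatterers are purely mechanical is a kinetic-level version of the problem of Fourier's law surveyed in \cite{BLR}.

Without collisions between particles, Bunimovich and Sinai \cite{BS} proved diffusion for planar arrays of finite horizon. In that model every particle keeps its speed, so local thermal equilibrium is not established. For infinite horizon the motion is superdiffusive \cite{SV}. Bardos, Dumas and Golse \cite{BDG} obtained a linear diffusion limit after replacing specular reflection by a random reflection law.

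The closest earlier result is due to Esposito, Garrido, Lebowitz and Marra \cite{EGLM}, following \cite{GL}. They keep the nonlinear operator $Q$, but represent the scatterers by an additional linear collision operator that randomizes the direction of the velocity. They derive coupled diffusion equations for density and temperature. A related limit for semiconductors is studied in \cite{BDGe}. In these works the relaxation of momentum is built into the equation. To our knowledge, the limit has not been established for actual elastic scatterers.

For specular reflection in a fixed domain, solutions near a global equilibrium were constructed in \cite{UA,Guo,KL1,KL2,KKL}. The corresponding $L^2$ coercivity is tied to Korn's inequality for tangential fields \cite{DV,BCMT,CK}; see \cite{DHHM} for an approach through space-time divergence inequalities. These estimates control all hydrodynamic fields at once. In \eqref{micro} the constant in such an estimate must degenerate, because density and temperature relax slowly. We need a separate bound for the momentum that does not depend on the number of cells.

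The idea for this bound comes from Fabricius and Gahn \cite[Lemma 4.1]{FG}, who studied Stokes flow with slip in thin perforated layers. They observed that a rigid motion can be tangent to one obstacle, but not to that obstacle and its periodic neighbors. This gives a Korn inequality on a fixed union of cells, and such inequalities can be summed. We apply their observation to the thirteen moment equations satisfied by a local Maxwellian. The resulting damping of momentum absorbs a term that would otherwise cause growth like $e^{C/\eps}$.

The remaining framework is classical: a Hilbert expansion with a remainder, as in Caflisch \cite{Ca}, and the $L^2$--$L^\infty$ method of Guo \cite{Guo} and Guo, Jang and Jiang \cite{GJJ}. A truncated velocity weight lets us treat arbitrary temperature ratios. The contributions of the paper are:
\begin{itemize}
\item a kinetic Korn inequality for specular reflection that is uniform in the number of scatterers;
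\item cell problems for the transport coefficients, with proofs of finiteness, positivity and Onsager symmetry for every periodic array of convex scatterers;
\item the nonlinear diffusion limit of \eqref{micro} for smooth local Maxwellian data of any amplitude, with a pointwise rate and convergence of the fluxes.
\end{itemize}

Section~\ref{sec:model} describes the model and Section~\ref{sec:main} states the results. Section~\ref{sec:korn} contains the Korn inequality and a pointwise estimate. The cell problems are solved in Section~\ref{sec:cell}, and the limit is proved in Section~\ref{sec:limit}. The appendices collect the facts we need about the billiard flow and the collision operator.

\section{The microscopic model}\label{sec:model}

\subsection{Geometry and notation}

The scatterers are subsets of $\R^3$ as in assumption (A1) below, and $E$ is the complement of their union. It is open and connected. With $\T^3=\R^3/\Z^3$ and $\eps^{-1}\in\mathbb N$, put
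\[
Y_f=E/\Z^3,\qquad \Omega^\eps=(\eps E)/\Z^3\subset\T^3,\qquad E_\eps=E/(\eps^{-1}\Z^3).
\]
We mostly use the microscopic variables $s=t/\eps^2$ and $y=x/\eps\in E_\eps$. Functions on $Y_f$ or $E_\eps$ are identified with periodic functions on $E$.

We write $\jv=(1+|v|^2)^{1/2}$ and
\[
M_{\rho,\theta}(v)=\rho(2\pi\theta)^{-3/2}e^{-|v|^2/(2\theta)},\qquad \mu=M_{1,1}.
\]
With $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+((v-u)\cdot\omega)\omega$, define
\begin{gather*}
Q_+(F,G)=\frac12\int_{\R^3\times S^2}|(v-u)\cdot\omega|\bigl(F(v')G(u')+G(v')F(u')\bigr)\,du\,d\omega,\\
\nu[F]=\int_{\R^3\times S^2}|(v-u)\cdot\omega|F(u)\,du\,d\omega,\qquad
Q(F,G)=Q_+(F,G)-\tfrac12\bigl(\nu[F]G+\nu[G]F\bigr).
\end{gather*}
For $M=M_{\rho,\theta}$ let $L_Mf=-2M^{-1/2}Q(M,\sqrt Mf)$, and put $L=L_\mu$. We split
\begin{equation}\label{split}
f=(a+b\cdot v+c|v|^2)\sqrt M+f^\perp,
\end{equation}
where the first term is the $L^2_v$-orthogonal projection of $f$ onto the kernel of $L_M$. The norm $\|\cdot\|$ is the $L^2$ norm in $(y,v)$, or in $y$ for functions of $y$ alone. We put $\|f\|_\nu=\|\jv^{1/2}f\|$.

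\subsection{The kinetic problem}

Let $(X_\tau,V_\tau)(y,v)$ be the billiard flow in $E$. It is defined almost everywhere and preserves $|v|$ and Lebesgue measure, see Appendix~\ref{app:billiard}. Put $\cD=\partial_s+v\cdot\nabla_y$.

We say that \emph{$\cD G=S$} if, for almost every $(y,v)$, the function $s\mapsto G(s,X_s,V_s)$ is absolutely continuous with derivative $S(s,X_s,V_s)$. This is the usual mild formulation, and it includes the specular boundary condition. Stationary equations are understood in the same way. Problem \eqref{micro} becomes $\cD F=Q(F,F)$ on $E_\eps$.

All solutions below have Gaussian decay in $v$. Invariance of the measure then gives three rules.
\begin{enumerate}[label=(S\arabic*)]
\item The product rule holds for multiplication by locally Lipschitz functions of $(s,y,|v|)$, and $\cD$ commutes with cut-offs in $|v|$.
\item For each polynomial $P(v)$ we have $\partial_s\int PG\,dv+\nabla\cdot\int vPG\,dv=\int PS\,dv$ in distributions. For $P=1$ and $P=|v|^2$ the test functions need not vanish on $\partial E$.
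\item On $Y_f$ or $E_\eps$ we have $\frac{d}{ds}\|G\|^2=2(S,G)$.
\end{enumerate}

\noindent\textbf{Assumptions.}
\begin{enumerate}[label=(A\arabic*)]
\item The scatterers are pairwise disjoint compact convex sets with nonempty interior and smooth boundary. They form a nonempty $\Z^3$-invariant family with finitely many orbits.
\item The pair $(\rho,\theta)\in C^\infty([0,T]\times\T^3)^2$ is a positive solution of the system \eqref{macro}--\eqref{fluxes} below, and $F^\eps(0,x,v)=M_{\rho(0,x),\theta(0,x)}(v)$.
\end{enumerate}

\begin{rem}
Assumption (A1) allows infinite horizon and flat pieces of boundary. The initial datum in (A2) does not depend on $\eps$ and contains no correctors.
\end{rem}

\section{Main results}\label{sec:main}

Let $\varphi_0=1$ and $\varphi_1=(|v|^2-5)/2$. For $\rho>0$, $i\in\{1,2,3\}$ and $\alpha\in\{0,1\}$, consider the cell problem with specular reflection
\begin{equation}\label{cell}
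v\cdot\nabla_yw_i^\alpha+\rho Lw_i^\alpha=v_i\varphi_\alpha\sqrt\mu\quad\text{in }Y_f\times\R^3,
\qquad (w_i^\alpha,\sqrt\mu)=(w_i^\alpha,|v|^2\sqrt\mu)=0 .
\end{equation}
The transport coefficients are
\[
K_{ij}^{\alpha\beta}(\rho)=\int_{Y_f}\int_{\R^3}v_i\varphi_\alpha\sqrt\mu\;w_j^\beta\,dv\,dy .
\]

\begin{thm}[Transport coefficients]\label{thm:K}
Assume (A1). Problem \eqref{cell} has a unique solution for which $e^{3|v|^2/16}w_i^\alpha$ is bounded. The $6\times6$ matrix $K(\rho)$ is smooth in $\rho\in(0,\infty)$, symmetric and positive definite.
\end{thm}

With the pressure $p=\rho\theta$, the macroscopic model is
\begin{equation}\label{macro}
|Y_f|\,\partial_t\rho+\nabla\cdot J=0,\qquad
\tfrac32|Y_f|\,\partial_t(\rho\theta)+\nabla\cdot\bigl(q+\tfrac52\theta J\bigr)=0 .
\end{equation}
The mass flux $J$ obeys Darcy's law and the heat flux $q$ obeys Fourier's law, each with a cross term:
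\begin{equation}\label{fluxes}
\begin{aligned}
J&=-\theta^{-1/2}\bigl(K^{00}(\rho)\nabla p+\rho K^{01}(\rho)\nabla\theta\bigr),\\
q&=-\theta^{1/2}\bigl(K^{10}(\rho)\nabla p+\rho K^{11}(\rho)\nabla\theta\bigr).
\end{aligned}
\end{equation}

\begin{thm}[Diffusion limit]\label{thm:main}
Assume (A1) and (A2), and let $\Theta=\max\theta$. There are $\eps_0,C>0$ such that for $\eps\le\eps_0$ problem \eqref{micro} has a solution $F^\eps\ge0$ on $[0,T]$ with
\begin{equation}\label{rate}
\bigl|F^\eps(t,x,v)-M_{\rho(t,x),\theta(t,x)}(v)\bigr|\le C\eps\,e^{-3|v|^2/(8\Theta)}
\end{equation}
for all $t\in[0,T]$ and almost all $(x,v)$. It is unique among solutions bounded by a Gaussian in $v$. If $F^\eps$ is extended by zero to the scatterers, then for every $t\in(0,T]$
\begin{equation}\label{fluxconv}
\frac1\eps\int vF^\eps\,dv\rightharpoonup J,\qquad
\frac1\eps\int v\frac{|v|^2}{2}F^\eps\,dv\rightharpoonup q+\tfrac52\theta J
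\end{equation}
weakly-$*$ in $L^\infty(\T^3)$.
\end{thm}

\begin{rem}\
\begin{enumerate}[label=(\roman*)]
\item By Theorem~\ref{thm:K} the macroscopic system is parabolic, see \eqref{symm}. Every smooth positive initial datum therefore generates a smooth positive solution on some time interval \cite[Chapter 15]{Ta}. Theorem~\ref{thm:main} applies on each compact subinterval of its maximal interval of existence.
\item Where $J=0$, eliminating $\nabla p$ gives $q=-\rho\sqrt\theta\,\bigl(K^{11}-K^{10}(K^{00})^{-1}K^{01}\bigr)\nabla\theta$. The matrix in parentheses is positive definite, so the thermal conductivity is finite and positive, also for infinite horizon.
\end{enumerate}
\end{rem}

\section{Korn inequality and \textit{a priori} estimates}\label{sec:korn}

Fix a scatterer $O$ and an open ball $B_0$ that contains $[0,1]^3$, $O$, $O+e_1$ and $O+e_2$. By Sard's theorem there are arbitrarily large concentric balls $B$ whose boundary is transversal to $\partial E$. Since $E$ is connected and has smooth boundary, $E\cap B_0$ lies in one component $U$ of $E\cap B$ when $B$ is large. This $U$ is a bounded Lipschitz domain. Put $\cU=(0,1)\times U$.

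Let $D(b)$ denote the symmetric gradient. For $\bu=(a,b,c)\in L^2(\cU)^5$ we have
\begin{equation}\label{thirteen}
\cD(a+b\cdot v+c|v|^2)=\partial_sa+v\cdot(\partial_sb+\nabla a)+(v\otimes v):(\partial_sc\,I+D(b))+|v|^2v\cdot\nabla c
\end{equation}
in the sense of distributions. We collect the coefficients in
\[
\cO\bu=\bigl(\partial_sa,\ \partial_sb+\nabla a,\ \partial_sc\,I+D(b),\ \nabla c\bigr).
\]
An $L^2$ field has no normal trace. We measure the failure of tangency through mass conservation, by the seminorm
\[
N_\theta(\bu)=\sup\Bigl\{\int_{\cU}(a+3\theta c)\partial_s\zeta+\theta\,b\cdot\nabla\zeta\ :\ \zeta\in C_c^\infty((0,1)\times B_0),\ \|\zeta\|_{H^1}\le1\Bigr\}.
\]

\begin{lem}\label{lem:korn}
Let $\theta$ lie in a compact subset of $(0,\infty)$. For every $\bu\in L^2(\cU)^5$ there are constants $\bar a,\bar c$ such that
\[
\|(a-\bar a,\,b,\,c-\bar c)\|_{L^2(\cU)}\le C\bigl(\|\cO\bu\|_{H^{-1}(\cU)}+N_\theta(\bu)\bigr).
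\]
\end{lem}

\begin{proof}
We first show that each third space-time derivative of $\bu$ is a linear combination of second derivatives of $\cO\bu$. Write $\equiv$ for equality modulo components of $\cO\bu$ and their derivatives. Since $\nabla c\equiv0$, we have $\partial_kD(b)\equiv0$. Hence
\[
\partial_i\partial_jb_k=\partial_iD_{jk}(b)+\partial_jD_{ik}(b)-\partial_kD_{ij}(b)\equiv0,
\qquad \partial_s^2b\equiv-\nabla\partial_sa\equiv0 .
\]
This covers all third derivatives of $b$. The remaining cases are $\partial_s^3c\equiv-\partial_s^2\partial_1b_1\equiv0$ and $\partial_i\partial_j\partial_ka\equiv-\partial_s\partial_i\partial_jb_k\equiv0$.

Ne\v cas' inequality \cite{Ne,AG} states that, on a bounded Lipschitz domain and for integers $m\ge0$, every $u\in H^{-m}$ satisfies
\[
\|u\|_{H^{-m}}\le C\bigl(\|u\|_{H^{-m-1}}+\|\nabla u\|_{H^{-m-1}}\bigr).
\]
Applying it on $\cU$ with $m=0,1,2$ gives $\|\bu\|_{L^2}\le C(\|\cO\bu\|_{H^{-1}}+\|\bu\|_{H^{-1}})$. The embedding $L^2\subset H^{-1}$ is compact. The usual contradiction argument therefore yields $\pi\in\ker\cO$ with
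\begin{equation}\label{peetre}
\|\bu-\pi\|_{L^2(\cU)}\le C\|\cO\bu\|_{H^{-1}(\cU)} .
\end{equation}
The space $\ker\cO$ consists of polynomials of degree at most two.

Now let $\pi=(a,b,c)$ be any element of $\ker\cO$. Then $c=c(s)$ and $b=\xi(s)+B(s)y$, where $B+c'I$ is skew-symmetric. In particular $\partial_s(a+3\theta c)+\theta\nabla\cdot b=0$. Integration by parts turns the integral defining $N_\theta(\pi)$ into $\theta\int_0^1\int_{\partial E}\zeta\,b\cdot\hat n$. Thus $N_\theta(\pi)=\theta N_1(\pi)$.

Suppose $N_1(\pi)=0$. Then $b$ is tangent to $\partial O$, $\partial O+e_1$ and $\partial O+e_2$. We argue as in \cite{FG}. For $y\in\partial O$ and $i=1,2$,
\[
Be_i\cdot\hat n(y)=b(s,y+e_i)\cdot\hat n(y+e_i)-b(s,y)\cdot\hat n(y)=0 .
\]
The normals of $O$ span $\R^3$, so $Be_1=Be_2=0$. It follows that $c'=-Be_1\cdot e_1=0$. Then $B$ is skew-symmetric of rank at most one, so $B=0$. Tangency now gives $\xi=0$, and $\cO\pi=0$ shows that $a$ is constant.

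Hence $N_1$ is a norm on the finite-dimensional space $\ker\cO/\{(\bar a,0,\bar c)\}$. Since $N_\theta(\pi)\le N_\theta(\bu)+C\|\bu-\pi\|_{L^2}$, the lemma follows from \eqref{peetre}.
\end{proof}

\begin{rem}
One scatterer is not enough. If $O$ is a ball, the rotations about its center are tangent to it and give elements of $\ker\cO$.
\end{rem}

\begin{prop}[Kinetic Korn inequality]\label{prop:korn}
Let $M=M_{\rho(s,y),\theta(s,y)}$. Assume that $(\rho,\theta)$ takes values in a fixed compact subset of $(0,\infty)^2$ and has Lipschitz constant at most $\delta\ge0$ on $[0,s_1]\times\R^3$. Suppose that
\begin{equation}\label{lin}
\cD(\sqrt Mf)=\sqrt M(-L_Mf+g).
\end{equation}
Let $\cU'\subset(0,s_1)\times E$ be a translate of $\cU$ by an element of $\R\times\Z^3$. Then there are constants $\bar a,\bar c$ such that the coefficients in \eqref{split} satisfy
\begin{equation}\label{localkorn}
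\int_{\cU'}|a-\bar a|^2+|b|^2+|c-\bar c|^2\le C\int_{\cU'}\int_{\R^3}\jv|f^\perp|^2+\jv^{-1}|g|^2+\delta^2|f|^2 .
\end{equation}
If all functions are defined on $E_\eps$ and $s_1\ge1$, then
\begin{equation}\label{globalkorn}
\int_0^{s_1}\|b\|^2\,ds\le C\int_0^{s_1}\|f^\perp\|_\nu^2+\|\jv^{-1/2}g\|^2+\delta^2\|f\|^2\,ds,
\end{equation}
with $C$ independent of $\eps$, $\delta$ and $s_1$.
\end{prop}

\begin{proof}
Let $\mathcal E^2$ be the integral on the right of \eqref{localkorn}. Let $M_*=M_{\rho_*,\theta_*}$ be the value of $M$ at one point of $\cU'$. For each fixed polynomial $P(v)$, the two functions
\[
\int P\bigl(\sqrt Mf-M_*(a+b\cdot v+c|v|^2)\bigr)dv
\qquad\text{and}\qquad
\int P\sqrt M(-L_Mf^\perp+g)\,dv
\]
have $L^2(\cU')$ norm at most $C\mathcal E$. By (S2), the moment $\int PM_*\,\cD(a+b\cdot v+c|v|^2)\,dv$ has $H^{-1}(\cU')$ norm at most $C\mathcal E$.

The Gram matrix of the polynomials of degree at most three with respect to $M_*\,dv$ is uniformly invertible. So \eqref{thirteen} gives $\|\cO\bu\|_{H^{-1}}\le C\mathcal E$.

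For $P=1$ the test functions may reach $\partial E$. The density and flux of $M_*(a+b\cdot v+c|v|^2)$ are $\rho_*(a+3\theta_*c)$ and $\rho_*\theta_*b$. Hence $N_{\theta_*}(\bu)\le C\mathcal E$, and Lemma~\ref{lem:korn} gives \eqref{localkorn}.

Finally, $(0,s_1)\times E_\eps$ is covered by translates of $\cU$ with bounded overlap. Summing over them gives \eqref{globalkorn}.
\end{proof}

We next pass from integral to pointwise bounds by the double iteration of \cite{Guo}. Fix $\nu_0,C_0>0$ and put $k(v)=C_0|v|^{-1}e^{-|v|^2/C_0}$. With convolution in $v$, define
\[
\cT h(s,y,v)=\int_0^se^{-\nu_0\jv\tau}(k*h)\bigl(s-\tau,X_{-\tau}(y,v),V_{-\tau}(y,v)\bigr)\,d\tau .
\]

\begin{lem}\label{lem:infty}
There are $r,C>0$, depending only on $E$, $\nu_0$ and $C_0$, with the following property. If $h\ge0$ is bounded on $[0,s_1]\times E\times\R^3$ and $h\le A+\cT h$ for a constant $A\ge 0$, then
\[
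\|h\|_\infty\le C\Bigl(A+\sup_{s,z}\|h(s)\|_{L^1((E\cap B_r(z))\times B_r(0))}\Bigr).
\]
\end{lem}

\begin{proof}
The operator $\cT$ is positive and bounded on $L^\infty$, so $h\le CA+\cT^2h$. Let $\cT_\ell$ be obtained from $\cT$ by restricting to $|v|\le\ell$ and $1/\ell\le\tau\le\ell$, and by cutting $k$ off outside $\{1/\ell\le|\cdot|\le\ell\}$. Then $\|\cT-\cT_\ell\|\le C/\ell$. Fix $\ell\ge2$ with $\|\cT^2-\cT_\ell^2\|\le\frac12$.

Put $\varrho=\int_{|u|\le2\ell}h\,du$. The truncated kernel is bounded, so Lemma~\ref{lem:disp} gives, almost everywhere,
\[
\int\cT_\ell h\,dv\le C\int_{1/\ell}^{\ell}\mathbf 1_{\tau\le s}\int_{|v|\le\ell}\varrho(s-\tau,X_{-\tau}(y,v))\,dv\,d\tau
\le C\sup_{s,z}\|\varrho(s)\|_{L^1(E\cap B_{\ell^2}(z))}.
\]
Also $\|\cT_\ell g\|_\infty\le C\|\int g\,dv\|_\infty$ for $g\ge0$. Apply this to $g=\cT_\ell h$, absorb $\frac12\|h\|_\infty$, and take $r=\ell^2$.
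\end{proof}

\section{Cell problems (Proof of Theorem \ref{thm:K})}\label{sec:cell}

Let $\psi=(1,|v|^2/2)$. For functions on $Y_f\times\R^3$ define
\[
\Pi G=\int_{Y_f}\!\int\psi\,G\,dv\,dy,\qquad
\cJ G=\int_{Y_f}\!\int v\otimes\psi\,G\,dv\,dy,\qquad
\cC_MG=v\cdot\nabla_yG-2Q(M,G).
\]
The conservation laws give $\Pi Q=0$ and $\Pi\cC_M=0$. Moreover $\cC_M(M\psi)=0$.

For $\theta_0>0$ let $\cX_{\theta_0}$ be the space with norm $\|e^{7|v|^2/(16\theta_0)}G\|_\infty$, and let $\cY_{\theta_0}=\jv\cX_{\theta_0}$. A superscript $\kappa$ denotes functions of $s\ge0$, with norm $\sup_se^{\kappa s}\|G(s)\|$ taken in the respective space. By Lemma~\ref{lem:weights}, $Q$ is bounded from $\cX_{\theta_0}\times\cX_{\theta_0}$ to $\cY_{\theta_0}$.

\begin{lem}\label{lem:cell}
Let $\rho_0,\theta_0>0$. There is $\kappa_0>0$ such that the following holds for $M=M_{\rho,\theta}$ with $(\rho,\theta)$ in a neighborhood of $(\rho_0,\theta_0)$.
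\begin{enumerate}[label=(\roman*)]
\item Let $0\le\kappa\le\kappa_0$, $G_{\rm in}\in\cX_{\theta_0}$ and $S\in\cY^\kappa_{\theta_0}$, with $\Pi G_{\rm in}=0$ and $\Pi S=0$. Then the problem $(\partial_s+\cC_M)G=S$, $G(0)=G_{\rm in}$ has a unique solution $G\in\cX^\kappa_{\theta_0}$.
\item Let $S\in\cY_{\theta_0}$ with $\Pi S=0$. Then there is a unique $G=\cC_M^{-1}S\in\cX_{\theta_0}$ with $\cC_MG=S$ and $\Pi G=0$.
\end{enumerate}
Both solution operators are bounded and depend smoothly on $(\rho,\theta)$ in operator norm.
\end{lem}

\begin{proof}
First let $M=M_0:=M_{\rho_0,\theta_0}$, and write $2Q(M,G)=-\nu[M]G+\cK_MG$. The operator $\cK_M$ is bounded on $\cX_{\theta_0}$ by Lemma~\ref{lem:weights}, and $\nu[M]\ge c_0\jv$. Iterating Duhamel's formula gives a unique solution on each finite interval. It satisfies $\Pi G(s)=0$. Put $f=G/\sqrt M$.

Suppose $S=0$. Since $\Pi G=0$, the cell averages of $a$ and $c$ vanish. Hence the constants $\bar a,\bar c$ in \eqref{localkorn} are themselves controlled by its right-hand side. With $\delta=0$, (S3) and \eqref{coercive} we obtain
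\[
\int_s^{s+1}\|f\|^2\le C\int_s^{s+1}(L_Mf,f)=\frac C2\bigl(\|f(s)\|^2-\|f(s+1)\|^2\bigr).
\]
As $\|f\|$ is nonincreasing, it decays exponentially. By density, the $L^2$ semigroup generated by $-v\cdot\nabla_y-L_M$ decays exponentially on the subspace $\Pi(\sqrt Mf)=0$.

For general $S$, Duhamel's formula in $L^2$ bounds $\sup_se^{\kappa s}\|f(s)\|$ by the norms of the data, provided $\kappa_0$ is small. The function $h=e^{\kappa s}e^{7|v|^2/(16\theta_0)}|G|$ satisfies $h\le A+\cT h$, with $A$ bounded by the same norms. Here we use Lemma~\ref{lem:weights}(ii) and $\int_0^\infty\jv e^{-\nu_0\jv\tau}d\tau=1/\nu_0$. Lemma~\ref{lem:infty} proves (i).

For (ii), apply (i) with $\kappa=0$, $G_{\rm in}=0$ and $S$ independent of $s$. Then $f(s)$ converges in $L^2$ as $s\to\infty$. The limit is a stationary solution and inherits the pointwise bound. Uniqueness follows from the decay of the semigroup.

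For nearby parameters write $\cC_M=\cC_{M_0}-2Q(M-M_0,\cdot)$. The map $(\rho,\theta)\mapsto M\in\cX_{\theta_0}$ is smooth near $(\rho_0,\theta_0)$. The perturbation is small from $\cX_{\theta_0}$ to $\cY_{\theta_0}\cap\ker\Pi$. A Neumann series gives all the remaining assertions.
\end{proof}

The spaces in the lemma are nested as $\theta_0$ or $\kappa$ varies. By uniqueness, the solutions obtained from different base points agree.

\begin{proof}[Proof of Theorem \ref{thm:K}]
The functions $\phi_i^\alpha=v_i\varphi_\alpha\sqrt\mu$ are odd in $v$. Lemma~\ref{lem:cell} with $\theta_0=1$ therefore gives existence, uniqueness and smoothness in $\rho$.

Let $\mathcal A=v\cdot\nabla_y+\rho L$. By (S3), the transport operator is skew-symmetric. By reversibility of the billiard flow, $\check w_i^\alpha(y,v)=-w_i^\alpha(y,-v)$ solves $(-v\cdot\nabla_y+\rho L)\check w_i^\alpha=\phi_i^\alpha$. Thus
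\[
K_{ij}^{\alpha\beta}=(\phi_i^\alpha,w_j^\beta)=(\check w_i^\alpha,\mathcal Aw_j^\beta)=(\check w_i^\alpha,\phi_j^\beta)=(w_i^\alpha,\phi_j^\beta)=K_{ji}^{\beta\alpha}.
\]

For $w=\sum\xi_i^\alpha w_i^\alpha$ we have $\xi\cdot K\xi=\rho(Lw,w)\ge0$. If this vanishes, then $w=(a+b\cdot v+c|v|^2)\sqrt\mu$. Comparing coefficients in \eqref{cell} gives $\nabla c=\frac12\xi^1$ and $\nabla a=\xi^0-\frac52\xi^1$ in $E$. Since $E$ is connected and $a,c$ are periodic, $\xi=0$.
\end{proof}

We record the symmetric form of the macroscopic model. For $\xi\in\R^{3\times2}$ define
\[
\mathbb L\xi=\cJ\,\cC_M^{-1}\Bigl(M\sum_{i,\alpha}\xi_i^\alpha v_i\psi_\alpha\Bigr),\qquad
H=|Y_f|\int\psi\otimes\psi\,M\,dv .
\]
The substitution $v=\sqrt\theta\,\tilde v$ turns $\cC_M$ into $\sqrt\theta\,\mathcal A$, acting on $G/\sqrt{\mu(\tilde v)}$. Moreover $\psi(v)=\Lambda^T\varphi(\tilde v)$, where $\Lambda=\left(\begin{smallmatrix}1&5\theta/2\\0&\theta\end{smallmatrix}\right)$ acts on the index $\alpha$. Hence
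\[
\mathbb L=\rho\sqrt\theta\,\Lambda^TK(\rho)\Lambda .
\]
Both $\mathbb L$ and $H$ are symmetric and positive definite.

Let $\lambda=(\log(\rho\theta^{-3/2}),-1/\theta)$, so that $M=(2\pi)^{-3/2}e^{\psi\cdot\lambda}$. Then $\Lambda\nabla\lambda=(\nabla\log p,\nabla\log\theta)$. So \eqref{macro}--\eqref{fluxes} is equivalent to
\begin{equation}\label{symm}
H\partial_t\lambda=\nabla\cdot(\mathbb L\nabla\lambda),\qquad
-\mathbb L\nabla\lambda=\bigl(J,\ q+\tfrac52\theta J\bigr).
\end{equation}

\section{Derivation of the macroscopic model (Proof of Theorem \ref{thm:main})}\label{sec:limit}

From now on $M=M_{\rho(t,x),\theta(t,x)}$ is given by (A2). Constants may depend on $E$, $T$ and $(\rho,\theta)$, but not on $\eps$. Put $W_0=e^{3|v|^2/(8\theta(t,x))}$.

\subsection{The two-scale expansion}

Call a function of $(t,x,y,v)$ an \emph{outer profile} if, near each $(t_0,x_0)$, it is a smooth function of $(t,x)$ with values in $\cX_{\theta(t_0,x_0)}$. Call a function of $(s,x,y,v)$ a \emph{layer profile} if, near each $x_0$, it is a smooth function of $x$ with values in $\cX^\kappa_{\theta(0,x_0)}$ for some $\kappa>0$.

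Since $\frac7{16}>\frac38$, compactness gives the following bounds. Outer profiles and their $(t,x)$-derivatives are $O(W_0^{-1})$. Layer profiles and their $x$-derivatives are $O(e^{-\kappa s}W_0^{-1})$ for $t$ in a fixed interval $[0,t_1]$.

\begin{lem}\label{lem:approx}
There is a function $F^a$ on $[0,T\eps^{-2}]\times E_\eps\times\R^3$ with $F^a(0)=F^\eps(0)$ and
\[
\cD F^a=Q(F^a,F^a)+\cR,\qquad |\cR|\le C\eps^6\jv W_0^{-1},\qquad |F^a-M|\le C_*\eps W_0^{-1}.
\]
Moreover, there is an outer profile $F_1$ with $\cJ F_1=-\mathbb L\nabla\lambda$ such that
\[
|F^a-M-\eps F_1|\le C(\eps^2+\eps e^{-\kappa s})W_0^{-1}.
\]
\end{lem}

\begin{proof}
We construct outer profiles $F_k$ and layer profiles $G_k$ for $1\le k\le5$. Put $F_0=M$ and $F_{-1}=G_0=0$. The equations are
\begin{align}
\cC_MF_k&=\Sigma_k:=-v\cdot\nabla_xF_{k-1}-\partial_tF_{k-2}+\sum_{\substack{i+j=k\\i,j\ge1}}Q(F_i,F_j),\label{outer}\\
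(\partial_s+\cC_{M|_{t=0}})G_k&=S_k:=-v\cdot\nabla_xG_{k-1}+\sum_{\substack{i+j=k\\i,j\ge1}}Q(2\hat F_i+G_i,G_j),\label{layer}
\end{align}
with $G_k|_{s=0}=-F_k|_{t=0}$. Here $\hat F_m=\sum_{i+2l=m}\frac{s^l}{l!}\partial_t^lF_i|_{t=0}$.

Assume that the profiles of index less than $k$ are known and that
\begin{equation}\label{induction}
\Pi\Sigma_k=0,\qquad \partial_t\Pi F_{k-1}+\nabla\cdot\cJ F_k^\circ=0,\qquad\text{where }F_k^\circ=\cC_M^{-1}\Sigma_k .
\end{equation}
For $k=1$ the source $\Sigma_1=-Mv\cdot\nabla(\psi\cdot\lambda)$ is odd in $v$, and $\cJ F_1^\circ=-\mathbb L\nabla\lambda$. So \eqref{induction} is then \eqref{symm}.

Set $F_k=F_k^\circ+M\,\psi\cdot\lambda_k$, with $\lambda_k(t,x)\in\R^2$ to be chosen. The added term is even in $v$ and does not contribute to $\cJ$. Hence \eqref{induction} gives $\Pi\Sigma_{k+1}=0$ for every $\lambda_k$, and $F^\circ_{k+1}$ is defined.

For $k\ge2$ the source $\Sigma_{k+1}$ is affine in $(\lambda_k,\nabla\lambda_k)$. For $k=1$ it also contains $Q(Ml,Ml)$ with $l=\psi\cdot\lambda_1$. Differentiating $Q(Me^{\tau l},Me^{\tau l})=0$ twice at $\tau=0$ shows that this term equals $\cC_M(Ml^2/2)$. Its contribution to $F_2^\circ$ is therefore even in $v$ and carries no flux. In all cases
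\[
\cJ F_{k+1}^\circ=-\mathbb L\nabla\lambda_k+B_k\lambda_k+g_k,
\]
with known smooth coefficients $B_k$ and $g_k$. The second condition in \eqref{induction} at level $k+1$ becomes
\[
\partial_t(H\lambda_k)=\nabla\cdot(\mathbb L\nabla\lambda_k-B_k\lambda_k-g_k).
\]
This is a linear, symmetric, uniformly parabolic system with smooth coefficients. For smooth initial values, Galerkin approximation and energy estimates give a smooth solution on $[0,T]\times\T^3$. We choose the initial value by
\[
H\lambda_k|_{t=0}=\int_0^\infty\Pi S_k\,ds,
\]
which involves only known profiles. By Lemma~\ref{lem:cell}, $F_k$ is an outer profile.

To solve \eqref{layer}, evaluate $M$ and $H$ at $t=0$ and put
\[
G_k'=-M\,\psi\cdot H^{-1}\int_s^\infty\Pi S_k\,d\tau .
\]
The difference $G_k-G_k'$ must solve \eqref{layer} with source $S_k-\partial_sG_k'$ and initial value $-F_k|_{t=0}-G_k'|_{s=0}$. Both lie in $\ker\Pi$. Lemma~\ref{lem:cell}(i) therefore yields a layer profile $G_k$. The powers of $s$ in $\hat F_i$ are absorbed by decreasing $\kappa$. This completes the induction.

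Take a smooth function $\eta(t)$ that equals one near $0$ and is supported in $[0,t_1)$. Define
\[
F^a=M+\sum_{k=1}^5\eps^k\bigl(F_k+\eta(t)G_k\bigr)\qquad\text{at }(t,x)=(\eps^2s,\eps y).
\]
Locally, each profile is a rapidly convergent Fourier series in its slow variables, with coefficients in the stated spaces. By \eqref{outer} and \eqref{layer}, the same holds for its derivative along the flow, with $\cY$ in place of $\cX$. The substitution and the chain rule are thus justified term by term.

Expand the outer profiles at $t=0$ by Taylor's formula wherever they multiply a layer profile. Equations \eqref{outer} and \eqref{layer} then cancel all terms of order at most $\eps^5$. The remaining terms are $O(\eps^6\jv W_0^{-1})$ by Lemma~\ref{lem:weights}, because $s^me^{-\kappa s}$ is bounded. The errors caused by $\eta$ are $O(e^{-c_0/\eps^2})$ in the same norm.
\end{proof}

\subsection{Estimate of the remainder}

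Fast particles carry the temperature of hot regions into cold ones. We therefore use the local temperature in the weight only up to the speed $v_\eps=\eps^{-1/4}$:
\[
\log W=\frac38\left(\frac{\min(|v|,v_\eps)^2}{\theta(t,x)}+\frac{(|v|^2-v_\eps^2)_+}{\Theta}\right).
\]
This weight satisfies the hypotheses of Lemma~\ref{lem:weights} uniformly in $(t,x,\eps)$. Also
\begin{equation}\label{W}
e^{3|v|^2/(8\Theta)}\le W\le W_0,\qquad |\cD\log W|\le C\eps v_\eps^2\jv=C\eps^{1/2}\jv .
\end{equation}

\begin{prop}\label{prop:rem}
Let $F$ solve $\cD F=Q(F,F)$ on $[0,s_1]$, where $s_1\le T\eps^{-2}$ and $F(0)=F^a(0)$. Put $R=F-F^a$. If $\|WR\|_\infty\le C_*\eps$ and $\eps$ is small, then $\|WR\|_\infty\le C\eps^{5/2}$. Neither $C$ nor the threshold for $\eps$ depends on $s_1$.
\end{prop}

\begin{proof}
With $Z=2(F^a-M)+R$ we have $\|WZ\|_\infty\le C\eps$ and
\begin{equation}\label{R}
\cD R=2Q(M,R)+Q(Z,R)-\cR,\qquad R(0)=0 .
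\end{equation}
Subscripts $<$ and $>$ denote multiplication by the indicator functions of $|v|\le v_\eps$ and $|v|>v_\eps$. Put $f=R_</\sqrt M$.

\emph{Step 1: the pointwise bound.} By \eqref{R},
\[
\cD(WR)+(\nu[M]-\cD\log W)\,WR=W\cK_MR+WQ(Z,R)-W\cR .
\]
By \eqref{W}, the damping coefficient is at least $\nu_0\jv$ for small $\eps$. Lemma~\ref{lem:weights} shows that $h=W|R|$ satisfies
\[
h\le C\eps\|h\|_\infty+C\eps^6+\cT h .
\]
For $|v|\le r\le v_\eps$ we have $h\le C|f|$. Lemma~\ref{lem:infty} therefore gives
\begin{equation}\label{pointwise}
\|WR\|_\infty\le C\bigl(\eps^6+\sup_s\|f(s)\|\bigr),
\end{equation}
where the last norm is taken over $E_\eps\times\R^3$.

\emph{Step 2: the equation for $f$.} By (S1), $f$ satisfies \eqref{lin} with $g=g_1+g_2$, where
\begin{align*}
\sqrt M\,g_1&=Q(Z_<,R_<),\\
\sqrt M\,g_2&=\bigl[Q(2M+Z,R_>)+Q(Z_>,R_<)\bigr]_<-\bigl[Q(2M+Z_<,R_<)\bigr]_>-\cR_< .
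\end{align*}
The function $g_1$ is orthogonal to $\ker L_M$. By \eqref{gamma},
\begin{equation}\label{g1}
\|\jv^{-1/2}g_1\|\le C\eps\|f\|_\nu\le C\eps\bigl(\|f\|+\|f^\perp\|_\nu\bigr).
\end{equation}

For the first bracket in $g_2$, apply Lemma~\ref{lem:weights}(i) with the weight $W^{5/6}$. In this weight $R_>$ and $Z_>$ have norm at most $Ce^{-c_0v_\eps^2}$. On $|v|\le v_\eps$ we have $W^{-5/6}M^{-1/2}\le Ce^{-|v|^2/(16\theta)}$.

For the second bracket use the weight $W_0$, in which $M$, $Z_<$ and $R_<$ are bounded. After division by $\sqrt M$, this bracket is at most $C\jv e^{-|v|^2/(8\theta)}$, and it is supported in $|v|>v_\eps$.

Both brackets thus contribute $O(e^{-c_0\eps^{-1/2}})$ in $L^2_v$, and $\cR$ contributes $O(\eps^6)$. Since $|E_\eps|\le\eps^{-3}$,
\begin{equation}\label{g2}
\|g_2\|\le C\eps^{9/2}.
\end{equation}

\emph{Step 3: the energy inequality.} From \eqref{lin} and (S3),
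\[
\frac{d}{ds}\|f\|^2+2(L_Mf,f)=-\iint_{|v|\le v_\eps}(\cD\log M)f^2+2(g_1,f^\perp)+2(g_2,f).
\]
We have $\cD\log M=\eps\,v\cdot\nabla_x\log M+\eps^2\partial_t\log M$. The second summand is $O(\eps^2\jv^2)$. It contributes at most $C\eps^2\|f\|^2+C\eps^2v_\eps\|f^\perp\|_\nu^2$.

The first summand is $O(\eps\jv^3)$ and odd in $v$. Insert \eqref{split}. The square of the even function $(a+c|v|^2)\sqrt M$ contributes nothing. The other terms contribute at most
\[
C\eps\|f\|\bigl(\|b\|+\|f^\perp\|\bigr)+C\eps v_\eps^2\|f^\perp\|_\nu^2 .
\]
Using \eqref{coercive}, \eqref{g1}, \eqref{g2} and Young's inequality, we obtain for small $\eps$
\begin{equation}\label{energy}
\frac{d}{ds}\|f\|^2+c_0\|f^\perp\|_\nu^2\le C\eps\|f\|\,\|b\|+C\eps^2\|f\|^2+C\eps^7 .
\end{equation}

\emph{Step 4: use of the Korn inequality.} For $s\le1$, the bound $\|b\|\le C\|f\|$ and \eqref{energy} give $\|f(s)\|^2\le C\eps^7$. For $s\ge1$, apply \eqref{globalkorn} with $\delta=C\eps$. Together with \eqref{g1} and \eqref{g2} it gives
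\[
\int_0^s\|b\|^2\le C\int_0^s\bigl(\|f^\perp\|_\nu^2+\eps^2\|f\|^2+\eps^9\bigr).
\]
In \eqref{energy} write $C\eps\|f\|\|b\|\le\gamma\|b\|^2+C_\gamma\eps^2\|f\|^2$, and integrate in time. For a small fixed $\gamma$, the term with $f^\perp$ is absorbed by the dissipation. Since $s\le T\eps^{-2}$, we are left with
\[
\|f(s)\|^2\le C\eps^2\int_0^s\|f\|^2+C\eps^5 .
\]
Gronwall's lemma gives $\|f(s)\|^2\le Ce^{CT}\eps^5$, and \eqref{pointwise} completes the proof.
\end{proof}

\subsection{Existence and passage to the limit}

Suppose a nonnegative solution exists up to time $s_0$, with $\|WR(s_0)\|_\infty\le\frac12C_*\eps$. This holds for $s_0=0$. On $[s_0,s_0+\tau_0]\cap[0,T\eps^{-2}]$ consider the complete metric space
\[
\mathcal B=\{F\ge0:\ \|W(F-F^a)\|_\infty\le C_*\eps\}.
\]
It contains $M$. For $F\in\mathcal B$ define $\tilde F$ by
\[
\cD\tilde F+\nu[F]\tilde F=Q_+(F,F),
\]
with the given value at $s_0$. Clearly $\tilde F\ge0$. With $R$ and $Z$ as above, $\tilde R=\tilde F-F^a$ solves
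\[
\cD\tilde R+\nu[F]\tilde R=\cK_MR+Q_+(Z,R)-\nu[R](F^a-M)-\cR .
\]
Here $\nu[F]-\cD\log W\ge\nu_0\jv$ for small $\eps$. Lemma~\ref{lem:weights} gives
\[
\|W\tilde R\|_\infty\le\tfrac12C_*\eps+C(\tau_0+\eps)\|WR\|_\infty+C\eps^6 .
\]
The same estimates for differences show that $F\mapsto\tilde F$ has Lipschitz constant at most $C(\tau_0+\eps)$. For small $\tau_0$ and $\eps$ it is a contraction of $\mathcal B$, and its fixed point continues the solution.

Proposition~\ref{prop:rem} then restores the bound $\frac12C_*\eps$ at the new endpoint. After finitely many steps we reach $T\eps^{-2}$, with $\|WR\|_\infty\le C\eps^{5/2}$. Lemma~\ref{lem:approx} and \eqref{W} now give \eqref{rate}.

For uniqueness, let $G$ be the difference of two solutions bounded by $Ce^{-\sigma|v|^2}$. On a short interval $[0,\tau]$ with $\tau\le\sigma/2$, use the weight $W_s=e^{(\sigma-s)|v|^2}$. Lemma~\ref{lem:weights}(i) gives
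\[
\|W_sG\|_\infty\le C\sup_v\int_0^\tau\jv e^{-|v|^2\tau'}d\tau'\;\|W_sG\|_\infty\le C(\tau+\sqrt\tau)\|W_sG\|_\infty .
\]
So $G=0$ on an interval of fixed length, and the argument can be repeated.

Finally, $M$ carries no flux. By Lemma~\ref{lem:approx} and the bound on $R$,
\[
\frac1\eps\int v\otimes\psi\,F^\eps\,dv=\int v\otimes\psi\,F_1(t,x,x/\eps,v)\,dv+O\bigl(\eps+e^{-\kappa t/\eps^2}\bigr)
\]
in $L^\infty(\Omega^\eps)$. The integral on the right is continuous in the slow variable, with values in bounded periodic functions of the fast one. Its extension by zero therefore converges weakly-$*$ to $\cJ F_1=-\mathbb L\nabla\lambda$. By \eqref{symm} this is \eqref{fluxconv}, and Theorem~\ref{thm:main} is proved.\qed

\section{Conclusion}

A periodic array of elastic scatterers, combined with collisions between particles, produces the nonlinear laws of Fourier and Darcy. The walls need no randomness or friction for this. Momentum is damped because no nonzero rigid motion or dilation is tangent to neighboring scatterers, and this mechanism acts on a fixed number of cells.

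The result starts from the Boltzmann equation and does not include a derivation from Newton's laws. It is also limited to the lifespan of the smooth macroscopic solution. Random arrays are not treated, since our expansion uses bounded correctors of high order.

\appendix

\section{The billiard flow}\label{app:billiard}

By (A1), distinct scatterers are at distance at least some $\ell_0>0$. By convexity, consecutive reflections occur on different scatterers, so reflections cannot accumulate. For almost every $(y,v)$ all contacts with $\partial E$ are transversal, and the resulting flow is reversible and preserves Lebesgue measure \cite[Chapter 6]{CFS}.

The next lemma combines two classical facts about convex scatterers: wave fronts expand \cite{Si}, and a trajectory with a given itinerary minimizes length \cite{BFK}.

\begin{lem}\label{lem:disp}
Let $\ell\ge1$. For almost every $(\tau,y)\in(0,\ell)\times E$ and every Borel function $\varrho\ge0$,
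\[
\int_{|v|\le\ell}\varrho(X_{\pm\tau}(y,v))\,dv\le C_\ell\,\tau^{-3}\int_{E\cap B_{\ell\tau}(y)}\varrho .
\]
\end{lem}

\begin{proof}
By reversibility it suffices to treat positive times. For almost every $(\tau,y)$, almost every $v$ gives a trajectory with transversal reflections that ends in $E$. These $v$ form an open set on which $v\mapsto X_\tau(y,v)$ is smooth.

Fix $\xi\in\R^3\setminus\{0\}$ and put $j(s)=\partial_vX_s\,\xi$. Between reflections $j$ is affine, and initially $j(s)=s\xi$. At a reflection, let $n$ be the normal pointing out of the scatterer and let $\mathsf R$ be the reflection in $n^\perp$. Denote by $\delta\tau$, $\delta z$ and $\delta n$ the variations of the time, the point and the normal. Then $\delta z=j^\pm+\delta\tau\,V^\pm$ is tangent, and
\[
j^+=\mathsf Rj^-,\qquad
\dot j^+=\mathsf R\dot j^--2(V^-\cdot\delta n)\,n-2(V^-\cdot n)\,\delta n .
\]
It follows that
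\[
j^+\cdot\dot j^+-j^-\cdot\dot j^-=-2(V^-\cdot n)(\delta n\cdot\delta z)\ge0,
\]
because $V^-\cdot n<0$ and the scatterer is convex. Hence $|j|$ is convex in $s$, and $|j(\tau)|\ge\tau|\xi|$. Therefore $|\det\partial_vX_\tau|\ge\tau^3$.

It remains to bound the number of preimages of a point $z$. Fix the sequence $O_1,\dots,O_m$ of scatterers that are hit, and put $z_0=y$ and $z_{m+1}=z$. Consider the convex function $\sum_i|z_{i+1}-z_i|$ on $O_1\times\dots\times O_m$. At the reflection points of a trajectory, its gradient in $z_i$ is a negative multiple of the outer normal of $O_i$. These points therefore form a minimizer.

Two minimizers have the same length. Their midpoint is also a minimizer, so equality in the triangle inequality shows that their first segments have the same direction. Thus the itinerary determines $v$. Since $m\le1+\ell^2/\ell_0$ and only boundedly many scatterers are within reach, the number of itineraries is bounded in terms of $\ell$. The area formula finishes the proof.
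\end{proof}

\section{The collision operator}

Let $M=M_{\rho,\theta}$ with $(\rho,\theta)$ in a compact subset of $(0,\infty)^2$, and put $\cK_MG=2Q_+(M,G)-\nu[G]M$. We use the following classical facts \cite[Chapter 3]{Gl}, which extend from $\mu$ to $M$ by scaling.

The function $\nu[M]$ is radial and comparable to $\jv$. The operator $L_M$ is symmetric, its kernel is spanned by $\sqrt M$, $v\sqrt M$ and $|v|^2\sqrt M$, and
\begin{equation}\label{coercive}
\int fL_Mf\,dv\ge c_0\int\jv|f^\perp|^2\,dv .
\end{equation}
The operator $M^{-1/2}\cK_MM^{1/2}$ is bounded on $L^2_v$. Its integral kernel is bounded in absolute value by
\begin{equation}\label{grad}
C\bigl(|v-u|+|v-u|^{-1}\bigr)e^{-\mathcal G},\qquad
\mathcal G=\frac{|v-u|^2}{8\theta}+\frac{(|v|^2-|u|^2)^2}{8\theta|v-u|^2}.
\end{equation}

We also use the standard bilinear estimate
\begin{equation}\label{gamma}
\bigl\|\jv^{-1/2}M^{-1/2}Q(\sqrt Mf,\sqrt Mg)\bigr\|_{L^2_v}\le C\|\jv^{1/2}f\|_{L^2_v}\|\jv^{1/2}g\|_{L^2_v}.
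\end{equation}
To see it, test the gain term with a function $\phi$ and apply the Cauchy--Schwarz inequality to the factors $f(v')g(u')$ and $\sqrt{M(u)}\,\phi(v)$. Then change variables $(v,u)\mapsto(v',u')$ and use $|v-u|\le\jv\langle u\rangle$. The loss terms are treated in the same way, without the change of variables.

\begin{lem}\label{lem:weights}
Let $W=e^{\Phi(|v|^2/2)}$, where $\Phi$ is concave and $\Phi(0)=0$, and let $\sigma>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\Phi'\ge\sigma$, then
\[
W|Q_+(F,G)|+W|\nu[F]G|\le C_\sigma\jv\,\|WF\|_\infty\|WG\|_\infty .
\]
\item If $\sigma\le\theta\Phi'\le1-\sigma$, then $W|\cK_MG|\le k*(W|G|)$. Here $k(v)=C_0|v|^{-1}e^{-|v|^2/C_0}$, and $C_0$ depends only on $\sigma$ and the range of $(\rho,\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\Phi$ is subadditive. By conservation of energy,
\[
W(v')W(u')\ge e^{\Phi((|v|^2+|u|^2)/2)}\ge W(v)\,e^{\sigma|u|^2/2}.
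\]
This proves the bound for $Q_+$. The bound for $\nu[F]G$ follows from $W(u)\ge e^{\sigma|u|^2/2}$.

For (ii), the kernel of $W\cK_MW^{-1}$ is the kernel in \eqref{grad} multiplied by the factor $W(v)\sqrt{M(v)}\big/\bigl(W(u)\sqrt{M(u)}\bigr)$. The logarithm of this factor is at most
\[
(1-2\sigma)\,\frac{\bigl||v|^2-|u|^2\bigr|}{4\theta}\le(1-2\sigma)\,\mathcal G .
\]
The remaining factor $e^{-2\sigma\mathcal G}\le e^{-\sigma|v-u|^2/(4\theta)}$ gives the claim.
\end{proof}

\end{document}
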